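\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{The zeros of Brauer classes ramified along a cubic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Serre gave an upper bound for the number of rational points of projective space at which a Brauer class of order two specializes to zero, and asked whether this bound is sharp. We answer his question in every dimension when the class is ramified along a geometrically irreducible cubic hypersurface. In particular, a net of conics with smooth discriminant contains $\asymp X^3/\sqrt{\log X}$ soluble conics of height at most $X$. The proof combines the half-dimensional sieve with an estimate for exponential sums on average over the modulus, which gives a level of distribution larger than $X^{3/2}$.
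\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

For a class $\alpha\in\Br\Q(\PP^n)$ of order two, let $Z\subset\PP^n$ be the ramification locus, that is, the union of the prime divisors along which $\alpha$ has a non-zero residue. Put $U=\PP^n\setminus Z$. Then $\alpha$ belongs to $\Br U$, and its zeros are counted by
\begin{equation*}
N(\alpha,X)=\#\{x\in U(\Q)\,:\,|x|\leqslant X,\ \alpha(x)=0\text{ in }\Br\Q\}.
\end{equation*}
Here $|x|$ is the largest absolute value of the coprime integer coordinates of $x$. When $\alpha$ comes from a family of conics, $N(\alpha,X)$ counts the members of the family which have a rational point.

In 1990, Serre \cite{serre} deduced from the large sieve that
\begin{equation}\label{intro:eq:serre}
N(\alpha,X)\ll\frac{X^{n+1}}{(\log X)^{r/2}},
\end{equation}
where $r$ is the number of irreducible components of $Z$. He asked whether this is the true order of magnitude when $\alpha$ has zeros. Loughran and Smeets \cite{ls} extended the bound to general fibrations and conjectured that it is sharp.

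An affirmative answer is known in several situations. Hooley \cite{hoo1} and Guo \cite{guo} treated the diagonal conics, where $Z$ consists of three lines; see also \cite{lrs}. Hooley \cite{hoo2} later treated the family of all plane conics. On $\PP^1$, Sofos \cite{sofos} dealt with conic bundles whose non-split fibres have total degree at most three, and Loughran and Matthiesen \cite{lm} with those whose non-split fibres lie over rational points. Further cases are accessible when a group acts on $U$ (see \cite{lou,ltt}), or when there are enough variables for the circle method (see \cite{sv}). None of these results applies to a general net of conics, for which $Z$ is a smooth plane cubic. To our knowledge, the question has not been answered for any class on $\PP^2$ ramified along a curve of positive genus.

We settle it for all geometrically irreducible cubics. There is no restriction on the dimension or on the singularities.

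\begin{thm}\label{intro:thm}
Let $n\geqslant2$, and let $\alpha\in\Br\Q(\PP^n)$ be a class of order two whose ramification locus is a geometrically irreducible cubic hypersurface. Assume that for each place $v$ of $\Q$ there is a point $x_v\in U(\Q_v)$ with $\alpha(x_v)=0$. Then, for $X$ large enough,
\begin{equation*}
N(\alpha,X)\asymp\frac{X^{n+1}}{\sqrt{\log X}}.
\end{equation*}
\end{thm}

The local assumption is necessary for $\alpha$ to have a zero. It holds automatically in the following application.

\begin{cor}\label{intro:cor}
Let $Q_0,\dots,Q_n$ be linearly independent ternary quadratic forms over $\Q$ with no common zero in $\PP^2(\Qbar)$. Assume that the determinant of $x_0Q_0+\dots+x_nQ_n$ is an absolutely irreducible cubic form in $x$. Then the number of $x\in\PP^n(\Q)$ with $|x|\leqslant X$ for which the conic
\begin{equation}\label{intro:eq:conic}
x_0Q_0(y)+\dots+x_nQ_n(y)=0
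\end{equation}
is smooth and has a rational point is $\asymp X^{n+1}/\sqrt{\log X}$. The hypotheses hold for every net of conics whose discriminant is a smooth cubic.
\end{cor}

The strategy is as follows. Let $F$ be a cubic form defining $Z$. Apart from a fixed finite set of places, $\alpha(x)$ can be locally non-trivial only at certain prime divisors of $F(x)$. Removing these primes is a sieve problem of dimension $1/2$. If we can sift up to a point $z$ slightly larger than $X^{3/2}$, then at most one such prime remains, and the reciprocity law excludes it. Iwaniec \cite{iwa} detects sums of two squares in the same way. The half-dimensional sieve gives a positive lower bound when the level of distribution exceeds $z$ by a power of $X$. We therefore need a level $X^{3/2+\delta}$.

By Poisson summation, the level depends on certain complete exponential sums $S(h;d)$. The critical case is $n=2$. There $S(h;d)$ typically has size about $d$, and termwise estimation stops at $X^{3/2}$, so we must find cancellation in the sum over the modulus (Theorem~\ref{exp:thm}). We evaluate $S(h;d)$ in terms of two Artin representations attached to the intersection of $Z$ with the line $h\cdot x=0$. The Dirichlet series which correlates two frequencies $h$ and $h'$ continues to the left of $s=1$, and has a pole there only for a thin set of pairs. A power saving then follows from Linnik's device of raising a sum to a high power, together with duality. This last technique is taken from Duke and Kowalski \cite{dk}; for its use with Artin representations, see \cite{lotz,los}. For $n\geqslant3$, either $Z$ is a cone over a plane curve, or we can conclude with the stratification theorem of Fouvry and Katz \cite{fk}, after refining one stratum by Bertini's theorem.

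\begin{rem}
The method determines the order of magnitude only. It does not give the asymptotic formula predicted in \cite{lrs}, and we do not treat geometrically reducible cubics.
\end{rem}

Corollary~\ref{intro:cor} is proved in Section~\ref{sec:ex}, where we also list some explicit families.

\medskip
\noindent{\it Notations.}
We write $e(z)=\exp(2\pi iz)$. The letter $p$ denotes a prime, and $\omega(d)$ is the number of primes dividing $d$. For a non-zero integer vector $h$, we denote by $|h|$ its maximum norm and by $c(h)$ the greatest common divisor of its coordinates, and we put $(d,h)=\gcd(d,c(h))$. The hyperplane $h\cdot x=0$ is written $h^\perp$. The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\eps$, on $\alpha$ and on the auxiliary data attached to $\alpha$ below.

\section{Brauer classes of order two}\label{sec:br}

Until the end of Section~\ref{sec:dens}, the class $\alpha$ is as in Theorem~\ref{intro:thm}, and $F\in\Z[x_0,\dots,x_n]$ is a primitive cubic form defining $Z$.

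We use the following property of residues \cite[\S3.7]{cts}. Let $\mathcal X$ be a regular scheme on which $2$ is invertible, let $\mathcal Z\subset\mathcal X$ be a regular irreducible divisor, and let $\beta\in\Br(\mathcal X\setminus\mathcal Z)[2]$. The residue $\partial\beta$ lies in $H^1(\mathcal Z,\Z/2)$. Let $f$ be a morphism from the spectrum of a discrete valuation ring to $\mathcal X$ which meets $\mathcal Z$ with finite multiplicity $\mu\geqslant1$. Then
\begin{equation}\label{br:eq:res}
\partial(f^*\beta)=\mu\, f^*(\partial\beta).
\end{equation}

The residue of $\alpha$ along $Z$ is a non-trivial element of $\Q(Z)^*/\Q(Z)^{*2}$. We represent it by $g/x_0^{\deg g}$, where $g$ is an integral form of even degree not divisible by $F$. After multiplying by a square, we may assume that $g$ is divisible by a non-zero partial derivative of $F$. In particular $\deg g>0$. Put
\begin{equation*}
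Z_0=Z\cap\{g=0\},\qquad Z^\circ=Z\setminus Z_0.
\end{equation*}
The variety $Z^\circ$ is smooth, and the equation $w^2=g(x)$ defines an \'etale double cover $\widetilde Z\to Z^\circ$. We use the same letters for the schemes over $\Z[1/2]$ given by these equations.

\begin{lemma}\label{br:lemma:1}
The variety $\widetilde Z$ is geometrically irreducible.
\end{lemma}

\begin{proof}
Suppose not. Then the residue becomes a square in $\Qbar(Z)$. Since $Z$ is geometrically irreducible, the residue is represented by a non-square constant $c\in\Q^*$. Restrict $\alpha$ to a rational line meeting $Z$ transversally at points of $Z^\circ$. By \eqref{br:eq:res}, the restriction has residue $c$ at each closed point of the intersection, and it is unramified elsewhere. By Faddeev's reciprocity law \cite[\S1.5]{cts}, the product of the norms of these residues is a square in $\Q$. This product is $c^3$, a contradiction.
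\end{proof}

Let $m_0$ be an even integer divisible by all primes below a sufficiently large bound depending on $\alpha$ and $g$. We shall enlarge $m_0$ a finite number of times. In particular, $F$ is absolutely irreducible and $\widetilde Z$ is geometrically irreducible modulo each $p\nmid m_0$. For such a prime and for $x\in\Z^{n+1}$, define
\begin{equation*}
b_p(x)=\begin{cases}
1&\text{if $p\mid F(x)$ and $\bigl(\frac{g(x)}p\bigr)\neq1$},\\
0&\text{otherwise}.
\end{cases}
\end{equation*}
Note that $b_p(x)=1$ if $p\mid x$, and that $b_p(tx)=b_p(x)$ if $p\nmid t$.

\begin{lemma}\label{br:lemma:2}
Let $p\nmid m_0$ and $x\in\Z^{n+1}$. If $F(x)\neq0$ and $b_p(x)=0$, then $\alpha(x)$ is trivial in $\Br\Q_p$.
\end{lemma}

\begin{proof}
For suitable $m_0$, the class $\alpha$ extends to the complement $\mathcal U$ of $\{F=0\}$ in $\PP^n_{\Z[1/m_0]}$. If $p\nmid F(x)$, then $x\in\mathcal U(\Z_p)$, and it suffices to recall that $\Br\Z_p=0$.

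If $p\mid F(x)$, then $g(x)$ is a non-zero square modulo $p$. We apply \eqref{br:eq:res} with $\mathcal X=\{g\neq0\}\subset\PP^n_{\Z[1/m_0]}$ and $\mathcal Z=Z^\circ$. The residue of $\alpha$ is the class of the cover $\widetilde Z$, because the two agree at the generic point of the regular scheme $\mathcal Z$. Hence the residue of $\alpha(x)$ is a power of the class of $g(x)$ in $\F_p^*/\F_p^{*2}$, which is trivial. The residue map is injective on $\Br\Q_p$, and the lemma follows.
\end{proof}

For square-free $d$ coprime to $m_0$ and for $h\in\Z^{n+1}$, put
\begin{equation*}
b_d=\prod_{p\mid d}b_p,\qquad S(h;d)=\sum_{x\bmod d}b_d(x)\,e\Bigl(\frac{h\cdot x}{d}\Bigr).
\end{equation*}
We have $S(th;d)=S(h;d)$ for $t$ coprime to $d$. Consequently the Chinese remainder theorem gives, without any twist,
\begin{equation*}
S(h;d)=\prod_{p\mid d}S(h;p).
\end{equation*}
Let $B_p\subset\PP^n(\F_p)$ be the set of points where $b_p=1$.

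\begin{lemma}\label{br:lemma:3}
For $p\nmid m_0$, we have
\begin{gather}
S(h;p)=1+p\,\#(B_p\cap h^\perp)-\#B_p,\label{br:eq:S}\\
\#B_p=\tfrac12p^{n-1}+O(p^{n-3/2}).\label{br:eq:B}
\end{gather}
Moreover, for $h\neq0$,
\begin{equation}\label{br:eq:triv}
S(h;p)\ll p^{n-1}(p,h).
\end{equation}
\end{lemma}

\begin{proof}
The origin contributes $1$ to $S(h;p)$. The non-zero vectors above a point of $B_p$ contribute $p-1$ if the point lies on $h^\perp$, and $-1$ otherwise. This is \eqref{br:eq:S}. Next,
\begin{equation}\label{br:eq:count}
\#B_p=\#Z^\circ(\F_p)-\tfrac12\#\widetilde Z(\F_p)+\#Z_0(\F_p),
\end{equation}
so that \eqref{br:eq:B} follows from Lemma~\ref{br:lemma:1} and the Lang--Weil estimate. If $p\nmid h$, then $Z\cap h^\perp$ has dimension $n-2$ modulo $p$, and so has $O(p^{n-2})$ points. This gives \eqref{br:eq:triv} for $p\nmid h$. The case $p\mid h$ follows from \eqref{br:eq:S} and \eqref{br:eq:B}.
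\end{proof}

\section{Exponential sums on average over the modulus}\label{sec:exp}

We call a sequence $(\gamma_d)$ \emph{admissible} if $|\gamma_d|\leqslant1$ and if it is supported on the square-free integers coprime to $m_0$. Consider the condition
\begin{equation*}
(C)\qquad\text{$n=2$, or $F$ is not a polynomial in three linear forms over $\Qbar$.}
\end{equation*}

\begin{thm}\label{exp:thm}
Assume $(C)$. There exists $\eta\in(0,1/8]$ such that, for $1\leqslant H\leqslant D^{3/8}$ and for every admissible sequence,
\begin{equation}\label{exp:eq:thm}
\sum_{0<|h|\leqslant H}\Bigl|\sum_{d\leqslant D}\gamma_dS(h;d)\Bigr|\ll D^{n+\eps}H^{3-\eta}.
\end{equation}
\end{thm}

We shall need two estimates of Cohen and Serre (\cite{cohen}, \cite[\S13.1]{serreMW}) for the number of integer points of norm at most $H$.
\begin{itemize}
\item[$(i)$] A thin subset of $\Q^s$ contains $O(H^{s-1/2}\log2H)$ such points.
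\item[$(ii)$] A geometrically irreducible affine variety of dimension $s$ which is not linear contains $O(H^{s-1/2}\log2H)$ such points.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{exp:thm} for $n=2$]
A general line meets $Z$ transversally in three points of $Z^\circ$. We can therefore choose a non-zero form $R\in2\Z[h_0,h_1,h_2]$ of positive degree such that $h^\perp$ has this property at every point of $\mathcal V=\Spec\Z[h_0,h_1,h_2,1/R]$. The six points of $\widetilde Z$ above $Z\cap h^\perp$ form a finite \'etale cover of $\mathcal V$. They come in three pairs, so the monodromy of this cover takes values in the group $\mathcal G$ of signed permutation matrices of size three.

The permutation representation of $\mathcal G$ on the six points is $1\oplus\rho_1\oplus\rho_2$. Here $\rho_1$ is the irreducible two-dimensional representation of the quotient $S_3$, and $\rho_2$ is the tautological representation of $\mathcal G$. Both are \emph{monomial}, by which we mean that they are direct sums of representations induced from one-dimensional characters. Indeed, $\rho_1$ is induced from a cubic character of $A_3$, and $\rho_2$ permutes a basis up to sign.

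Let $G^0\subset\mathcal G$ be the monodromy group over $\Qbar$. The total space of the cover is open in a vector bundle over $\widetilde Z$, so it is geometrically irreducible by Lemma~\ref{br:lemma:1}. Thus $G^0$ is transitive on the six points, which means that
\begin{equation}\label{exp:eq:inv}
\rho_1\text{ and }\rho_2\text{ have no non-zero vector fixed by }G^0.
\end{equation}

Let $h\in\Z^3$ with $R(h)\neq0$. Specialization gives Artin representations $\rho_{1,h}$ and $\rho_{2,h}$ of $\Gal(\Qbar/\Q)$, unramified at the primes not dividing $R(h)$. At such a prime, let $t_{i,h}(p)$ be the trace of Frobenius in $\rho_{i,h}$. Put $t_{i,h}(p)=0$ if $p\mid R(h)$, and extend $t_{i,h}$ to a completely multiplicative function.

For $p\nmid m_0R(h)$, the line $h^\perp$ contains $1+t_{1,h}(p)$ points of $Z(\F_p)$. The sum of the Legendre symbols of $g$ at these points is $t_{2,h}(p)$. Hence
\begin{equation*}
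\#(B_p\cap h^\perp)=\tfrac12\bigl(1+t_{1,h}(p)-t_{2,h}(p)\bigr).
\end{equation*}
By Lemma~\ref{br:lemma:3}, we obtain for all $p\nmid m_0$
\begin{equation}\label{exp:eq:eval}
\frac{S(h;p)}{p}=\frac{t_{1,h}(p)}2-\frac{t_{2,h}(p)}2+\xi_h(p),\qquad
\xi_h(p)\ll(p,h)\Bigl(\frac{(p,R(h))}{p}\Bigr)^{1/2}.
\end{equation}
Extend $\xi_h$ multiplicatively to the square-free integers coprime to $m_0$, and by zero to the other integers. For $d\leqslant D_0\ll D$, the divisor bound gives
\begin{equation}\label{exp:eq:xi}
\xi_h(d)\ll D^\eps c(h),\qquad\sum_{d\leqslant D_0}|\xi_h(d)|\ll D^\eps c(h)D_0^{1/2}.
\end{equation}
The cancellation comes from the next lemma, which is proved at the end of the section.

\begin{lemma}\label{exp:lemma}
There is an integer $k\geqslant2$ such that, for $i\in\{1,2\}$, for $M\geqslant H^{1/4}\geqslant1$ and for every admissible sequence,
\begin{equation*}
\sum_{\substack{|h|\leqslant H\\R(h)\neq0}}\Bigl|\sum_{d\leqslant M}\gamma_d\,t_{i,h}(d)\Bigr|^2\ll H^{3-1/(2k)}M^{2+\eps}.
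\end{equation*}
\end{lemma}

There are $O(H^2)$ vectors $h\neq0$ with $R(h)=0$. By \eqref{br:eq:triv}, they contribute $O(D^{2+\eps}H^2)$ to \eqref{exp:eq:thm}. For the other vectors, \eqref{exp:eq:eval} gives
\begin{equation*}
S(h;d)=d\sum_{d_0d_1d_2=d}\xi_h(d_0)\,\frac{t_{1,h}(d_1)}{2^{\omega(d_1)}}\,\frac{t_{2,h}(d_2)}{(-2)^{\omega(d_2)}}.
\end{equation*}
We divide the sum into $O(D^\eps)$ ranges $D_i\leqslant d_i<2D_i$, with $D_0D_1D_2\leqslant D$. We shall use the bound $\sum_{0<|h|\leqslant H}c(h)^2\ll H^3\log2H$.

Suppose first that $D_1,D_2<H^{1/4}$. By the second estimate in \eqref{exp:eq:xi}, the range contributes
\begin{equation*}
\ll D^{1+\eps}H^3D_0^{1/2}D_1D_2\leqslant D^{3/2+\eps}H^{13/4}\leqslant D^{2+\eps}H^{11/4}.
\end{equation*}
Suppose next that $D_1\geqslant H^{1/4}$. For fixed $d_0$ and $d_2$, the coefficients $\gamma_d\,(d/D)\,2^{-\omega(d_1)}$, restricted to our range and to $d=d_0d_1d_2\leqslant D$, form an admissible sequence in $d_1$. This sequence does not depend on $h$. The remaining factor is $O(D^{1+\eps}c(h))$. By Cauchy's inequality in $h$ and Lemma~\ref{exp:lemma}, the range contributes
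\begin{equation*}
\ll D_0D_2\cdot D^{1+\eps}H^{3/2}\cdot H^{3/2-1/(4k)}D_1\leqslant D^{2+\eps}H^{3-1/(4k)}.
\end{equation*}
The case $D_2\geqslant H^{1/4}$ is symmetric. We obtain \eqref{exp:eq:thm} with $\eta=1/(4k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{exp:thm} for $n\geqslant3$]
We use the following case of \cite[Theorem~1.1]{fk}. Let $V\subset\A^{n+1}_\Z$ be locally closed, with $\dim V_{\mathbb C}\leqslant n$. There are closed subschemes $Y_j\subset\A^{n+1}_\Z$, of relative dimension at most $n+1-j$, such that
\begin{equation*}
\sum_{x\in V(\F_p)}\chi(\varphi(x))\,e\Bigl(\frac{h\cdot x}p\Bigr)\ll p^{(n+j-1)/2}\qquad(h\notin Y_j(\F_p))
\end{equation*}
for every invertible function $\varphi$ on $V$ and every multiplicative character $\chi$ modulo $p$.

Put $J=n-2$. We apply this to $\{F=0,\ g\neq0\}$ and to $\{F=g=0\}$, and take the union of the exceptional subschemes. This gives
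\begin{equation}\label{exp:eq:strata}
S(h;p)\ll p^{(n+j-1)/2}\qquad(h\notin Y_j(\F_p),\ 1\leqslant j\leqslant J).
\end{equation}
Since $S(h;p)$ is invariant under scaling of $h$, we may replace the equations of $Y_j$ by their homogeneous components, after enlarging $m_0$. We may thus assume that each $Y_j$ is a cone containing the origin.

The cone $Y_J$ has dimension at most three. We claim that it can be chosen so that
\begin{equation}\label{exp:eq:few}
\#\{h\in\Z^{n+1}\cap Y_J(\Q)\,:\,|h|\leqslant H\}\ll H^{5/2}\log2H.
\end{equation}
Call a vector $h$ over a field \emph{good} if the inverse image of $h^\perp$ in $\widetilde Z$ is geometrically irreducible of dimension $n-2$, and if $\dim(Z_0\cap h^\perp)\leqslant n-3$. This is a constructible condition on $\A^{n+1}_{\Z[1/2]}$. If $h$ is good modulo $p$, then the analogue of \eqref{br:eq:count} on $h^\perp$ and the Lang--Weil estimate give
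\begin{equation*}
\#(B_p\cap h^\perp)=\tfrac12p^{n-2}+O(p^{n-5/2}).
\end{equation*}
Lemma~\ref{br:lemma:3} then gives $S(h;p)\ll p^{n-3/2}$, which is the bound \eqref{exp:eq:strata} for $j=J$. Enlarging $m_0$ again, we may therefore replace $Y_J$ by the closure of the set of its points in characteristic zero which are not good.

Suppose that the new $Y_J$ has, over $\Qbar$, a component $T$ which is a linear space of dimension three. Then the general point of $T$ is not good. View a basis of $T$ as three linear forms $\ell_1,\ell_2,\ell_3$. The rational map $(\ell_1:\ell_2:\ell_3)$ from $\widetilde Z$ to $\PP^2$ is dominant. Otherwise $F$ would divide a non-zero form in $\ell_1,\ell_2,\ell_3$ and would itself be such a form, contrary to $(C)$. The base locus $\{\ell_1=\ell_2=\ell_3=0\}$ has dimension $n-3$, so it contains no component of $Z_0$ and no component of a hyperplane section of $Z$. By Bertini's irreducibility theorem \cite[Th\'eor\`eme~6.3]{jou}, the general point of $T$ is good, a contradiction.

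We now apply $(ii)$ to the geometrically irreducible components of $Y_J$ of dimension three. The rational points of the other components lie on varieties of dimension at most two. This proves \eqref{exp:eq:few}.

For given $h$ and $d$, let $q_j$ be the product of the primes $p\mid d$ such that $h\in Y_j(\F_p)$. At each prime, we use \eqref{exp:eq:strata} with the least possible $j$, or \eqref{br:eq:triv} if $h$ lies in every $Y_j(\F_p)$. We get
\begin{equation}\label{exp:eq:point}
S(h;d)\ll d^{n/2+\eps}(d,h)\,(q_1\cdots q_J)^{1/2}.
\end{equation}

By Noether normalization, there are independent integral linear forms $u_1,\dots,u_{n+1}$ in $h$ such that, for each $j$, the map $(u_1,\dots,u_{n+1-j})$ is finite on $Y_j$ over $\Q$. For each $i>n+1-j$, there is thus an integral polynomial
\begin{equation*}
P_{j,i}(u_1,\dots,u_{n+1-j},u_i)
\end{equation*}
which vanishes on $Y_j$ and whose leading coefficient in $u_i$ is a non-zero constant. We may assume that both properties persist modulo every $p\nmid m_0$. Let $q\leqslant D$ be square-free and coprime to $m_0$. When the other variables are fixed, the congruence $P_{j,i}\equiv0\pmod q$ has
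\begin{equation}\label{exp:eq:roots}
\ll D^\eps(1+H/q)
\end{equation}
solutions with $u_i\ll H$. We distinguish three kinds of pairs $(h,d)$ in \eqref{exp:eq:thm}.

First, suppose that $q_J\leqslant D^{4/5}$. Fix $d$ and its divisors $q_1,\dots,q_J$ and $c=(d,h)\leqslant H$. There are $O((H/c)^3)$ choices for $u_1,u_2,u_3$. We then choose $u_4,\dots,u_{n+1}$ successively, using $P_{j,n+2-j}$ modulo $q_j$ for $j=J,\dots,1$. By \eqref{exp:eq:point} and \eqref{exp:eq:roots}, these vectors contribute
\begin{equation*}
\ll D^{n/2+\eps}H^3\prod_{j=1}^J\bigl(q_j^{1/2}+H\bigr).
\end{equation*}
Every factor of the product is at most $2D^{1/2}$, and the last one is at most $2D^{2/5}$. Summing over $d$ and its divisors, we obtain $O(D^{n-1/10+\eps}H^3)$.

Second, suppose that $h\in Y_J(\Q)$. By \eqref{br:eq:triv} and \eqref{exp:eq:few}, these pairs contribute $O(D^{n+\eps}H^{5/2})$.

Third, suppose that $q_J>D^{4/5}$ and $h\notin Y_J(\Q)$. We count the pairs $(h,q_J)$ as in Ekedahl's sieve \cite{eke}. Assume that $P_{J,i}(u_1,u_2,u_3,u_i)\neq0$ for some $i\geqslant4$. There are $O(H^4)$ choices for these four variables, and then $O(D^\eps)$ choices for the divisor $q_J$ of this value. By \eqref{exp:eq:roots}, there are $O(D^\eps)$ choices for the remaining variables. If instead all the $P_{J,i}$ vanish at $h$, there are $O(H^3)$ choices for $h$, and $q_J$ divides the non-zero value at $h$ of one of the equations of $Y_J$. Altogether there are $O(H^4D^\eps)$ pairs $(h,q_J)$. Since $d/q_J\leqslant D^{1/5}$ and $S(h;d)\ll D^{n-1+\eps}H$, the contribution is
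\begin{equation*}
\ll D^{n-4/5+\eps}H^5\leqslant D^{n-1/20+\eps}H^3.
\end{equation*}
As $D\geqslant H^{8/3}$, the three estimates give \eqref{exp:eq:thm} with $\eta=1/8$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{exp:lemma}]
We omit the index $i$. All vectors $h,h'$ below have norm at most $H$ and satisfy $R(h)R(h')\neq0$. Let $\Sigma_h$ be the inner sum in the lemma. Put $K=M^k$, and let $\mathcal N$ be the set of positive integers not divisible by the $(k+1)$-th power of any prime. Then
\begin{equation*}
\Sigma_h^k=\sum_{\nu\leqslant K,\ \nu\in\mathcal N}a_\nu\,t_h(\nu),
\end{equation*}
where $a_\nu\ll K^\eps$ does not depend on $h$. Write $|\Sigma_h|^k=\theta_h\Sigma_h^k$ with $|\theta_h|=1$, sum over $h$, and apply Cauchy's inequality in $\nu$. After inserting the weight $\exp(-\nu/K)$ and expanding the square, we find
\begin{equation}\label{exp:eq:dual}
\Bigl(\sum_h|\Sigma_h|^k\Bigr)^2\ll K^{1+\eps}\sum_{h,h'}|T(h,h')|,
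\end{equation}
where
\begin{equation*}
T(h,h')=\sum_{\nu\in\mathcal N}t_h(\nu)\overline{t_{h'}(\nu)}\exp(-\nu/K).
\end{equation*}
Since $|t_h(\nu)|\leqslant3^{k\omega(\nu)}$ on $\mathcal N$, we always have $T(h,h')\ll K^{1+\eps}$.

Consider the product of two copies of our cover, over $\mathcal V_\Q\times\mathcal V_\Q$. Its monodromy group is a subgroup of $\mathcal G\times\mathcal G$ containing $G^0\times G^0$. By Hilbert's irreducibility theorem \cite[\S9.2]{serreMW}, the Galois group of the specialization at $(h,h')$ is the whole monodromy group, unless $(h,h')$ lies in a fixed thin subset of $\Q^6$. By $(i)$, the pairs in this thin set contribute $O(H^{11/2}K^{1+\eps})$ to the sum over $h,h'$.

Let $(h,h')$ be any other pair, and put $\pi=\rho_h\otimes\overline{\rho_{h'}}$. By \eqref{exp:eq:inv}, the representation $\pi$ has no non-zero fixed vector. It is monomial, because this property is preserved by restriction and by tensor products. Hence the Artin $L$-function $L(s,\pi)$ is a product of Hecke $L$-functions of non-trivial characters of finite order, and it is entire. The field cut out by $\pi$ has bounded degree and is unramified at the primes not dividing $R(h)R(h')$. All the discriminants and conductors involved are therefore bounded by a fixed power of $2H$. The convexity bound gives
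\begin{equation*}
L(s,\pi)\ll(H|s|)^{A}\qquad(\Re s\geqslant3/4),
\end{equation*}
with a constant $A>0$ independent of $k$.

Now write
\begin{equation*}
\sum_{\nu\in\mathcal N}\frac{t_h(\nu)\overline{t_{h'}(\nu)}}{\nu^s}=L(s,\pi)E(s).
\end{equation*}
Each Euler factor of $E(s)$ is a polynomial in $p^{-s}$. For $\Re s\geqslant3/4$, it is $1+O(p^{-3/2})$ if $p\nmid R(h)R(h')$, and it is $O(1)$ otherwise. Thus $E(s)$ is holomorphic and $O(H)$ in this half-plane. We express $T(h,h')$ as a Mellin integral with kernel $\Gamma(s)K^s$ and move the contour to $\Re s=3/4$. No pole is crossed, so
\begin{equation*}
T(h,h')\ll H^{A+1}K^{3/4}.
\end{equation*}
Choose $k\geqslant16A+24$. Then $K\geqslant H^{4A+6}$, and $T(h,h')\ll KH^{-1/2}$.

It follows from \eqref{exp:eq:dual} that $\sum_h|\Sigma_h|^k\ll H^{11/4}M^{k+\eps}$. Finally, H\"older's inequality gives
\begin{equation*}
\sum_h|\Sigma_h|^2\ll H^{3(1-2/k)}\bigl(H^{11/4}M^{k+\eps}\bigr)^{2/k}\ll H^{3-1/(2k)}M^{2+\eps}.\qedhere
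\end{equation*}
\end{proof}

\section{Density of the zeros}\label{sec:dens}

We first convert Theorem~\ref{exp:thm} into a level of distribution. Fix a multiple $m$ of $m_0$, a vector $a\in\Z^{n+1}$, and a smooth function $W$ with compact support in $\R^{n+1}$. Let $\widehat W$ be its Fourier transform. For square-free $d$ coprime to $m$, put $\kappa(d)=S(0;d)/d^{n+1}$, and define $r_d$ by
\begin{equation}\label{dens:eq:rd}
\sum_{x\equiv a\bmod m}b_d(x)\,W\Bigl(\frac xX\Bigr)=\kappa(d)\,\widehat W(0)\Bigl(\frac Xm\Bigr)^{n+1}+r_d.
\end{equation}
We put $r_d=0$ for all other $d$.

\begin{prop}\label{dens:prop}
Assume $(C)$. There exists $\delta>0$ such that
\begin{equation*}
\sum_{d\leqslant X^{3/2+\delta}}|r_d|\ll X^{n+1-\delta}.
\end{equation*}
\end{prop}

\begin{proof}
Let $\delta=\eta/8$. Poisson summation modulo $md$ and the invariance of $S(h;d)$ under scaling give
\begin{equation*}
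r_d=\Bigl(\frac X{md}\Bigr)^{n+1}\sum_{h\neq0}\widehat W\Bigl(\frac{Xh}{md}\Bigr)\,e\Bigl(\frac{\bar d\,a\cdot h}{m}\Bigr)S(h;d),
\end{equation*}
where $d\bar d\equiv1\pmod m$. It is enough to consider the $d$ in a range $D/2<d\leqslant D$, with $D\leqslant X^{3/2+\delta}$, which lie in a fixed class modulo $m$. On this set the exponential factor does not depend on $d$, and $|r_d|=\gamma_dr_d$ for an admissible sequence supported on the set.

Put $H=DX^{\eps-1}$. By the rapid decay of $\widehat W$, the terms with $|h|>H$ contribute $O(1)$. We may therefore assume that $H\geqslant1$. Since $\delta\leqslant1/64$, we have $H\leqslant D^{3/8}$ for small $\eps$.

On $[D/2,D]$, the function $t\mapsto t^{-n-1}\widehat W(Xh/(mt))$ is $O(D^{-n-1})$ and its derivative is $O(D^{-n-2})$, uniformly in $h$ and $X$. Write $A_h(t)=\sum_{d\leqslant t}\gamma_dS(h;d)$. Partial summation shows that the remaining terms contribute
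\begin{equation*}
\ll\Bigl(\frac XD\Bigr)^{n+1}\Bigl(\sum_{0<|h|\leqslant H}|A_h(D)|+\frac1D\int_{D/2}^D\sum_{0<|h|\leqslant H}|A_h(t)|\,dt\Bigr).
\end{equation*}
By Theorem~\ref{exp:thm}, this is
\begin{equation*}
\ll X^{n+1+\eps}\,\frac{(D/X)^{3-\eta}}{D}\ll X^{n+1+\eps-\eta/2+2\delta}=X^{n+1-2\delta+\eps}.
\end{equation*}
Summing over the $O(\log X)$ ranges proves the proposition.
\end{proof}

We use the half-dimensional sieve in the following form (\cite{iwa}, \cite[Theorem~11.13]{fi}). Let $(w_\nu)$ be a finite sequence of non-negative numbers, let $\mathcal P$ be a set of primes, and let $P(z)$ be the product of the primes of $\mathcal P$ below $z$. Suppose that $\sum_{d\mid\nu}w_\nu=\kappa(d)\mathcal M+r_d$ for $d\mid P(z)$, where $\kappa$ is multiplicative, $0\leqslant\kappa(p)<1$, and
\begin{equation}\label{dens:eq:dim}
\prod_{\substack{y_1\leqslant p<y_2\\p\in\mathcal P}}(1-\kappa(p))^{-1}\leqslant\Bigl(\frac{\log y_2}{\log y_1}\Bigr)^{1/2}\Bigl(1+O\Bigl(\frac1{\log y_1}\Bigr)\Bigr)\qquad(2\leqslant y_1<y_2).
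\end{equation}
Then, for each fixed $s>1$, there is a constant $f(s)>0$ such that, as $z\to\infty$,
\begin{equation}\label{dens:eq:sieve}
\sum_{(\nu,P(z))=1}w_\nu\geqslant\bigl(f(s)+o(1)\bigr)\,\mathcal M\prod_{p\mid P(z)}(1-\kappa(p))-\sum_{\substack{d\leqslant z^s\\d\mid P(z)}}|r_d|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{intro:thm}]
The upper bound is \eqref{intro:eq:serre} with $r=1$. For the lower bound, we first assume $(C)$.

For each place $v$, the map $x\mapsto\alpha(x)$ is locally constant on $U(\Q_v)$. Represent the points $x_p$, for $p\mid m_0$, by primitive vectors over $\Z_p$. The Chinese remainder theorem provides a power $m$ of $m_0$ and a vector $a$ with the following property: every $x\equiv a\pmod m$ is coprime to $m$, has $F(x)\neq0$, and satisfies $\alpha(x)=0$ in $\Br\Q_p$ for all $p\mid m$. In the same way, we choose $W\geqslant0$, not identically zero, supported in a small ball inside $[-1,1]^{n+1}$ on which $F\neq0$ and $\alpha$ is trivial in $\Br\R$.

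Let $\mathcal P$ be the set of primes not dividing $m$, and let $z=X^{3/2+\delta/2}$. To each $x$ we attach the product $\nu(x)$ of the primes $p\mid P(z)$ with $b_p(x)=1$. Let $w_\nu$ be the sum of $W(x/X)$ over the $x\equiv a\pmod m$ with $\nu(x)=\nu$. The congruence sums of this sequence are given by \eqref{dens:eq:rd}, with $\mathcal M=\widehat W(0)(X/m)^{n+1}$. By Lemma~\ref{br:lemma:3},
\begin{equation*}
\kappa(p)=\frac1{2p}+O(p^{-3/2}).
\end{equation*}
Thus $\kappa(p)<1$ on $\mathcal P$ for suitable $m_0$, and \eqref{dens:eq:dim} follows from Mertens' theorem. We apply \eqref{dens:eq:sieve} with $z^s=X^{3/2+\delta}$ and bound the remainder by Proposition~\ref{dens:prop}. This produces
\begin{equation*}
\gg\frac{X^{n+1}}{\sqrt{\log X}}
\end{equation*}
vectors $x\equiv a\pmod m$ such that $W(x/X)>0$ and $b_p(x)=0$ for all $p\mid P(z)$.

Let $x$ be one of these vectors. No prime below $z$ divides $x$, and $|x|\leqslant X<z$, so $x$ is primitive. By the choice of $a$ and $W$ and by Lemma~\ref{br:lemma:2}, the class $\alpha(x)$ is locally trivial everywhere, except possibly at the primes $p\geqslant z$ dividing $F(x)$. Since $0<|F(x)|\ll X^3$ and $z^2=X^{3+\delta}$, there is at most one such prime when $X$ is large. The local invariants of $\alpha(x)$ add up to zero, so they all vanish, and $\alpha(x)=0$ in $\Br\Q$. Each point of $\PP^n(\Q)$ arises from at most two primitive vectors. This proves the theorem under $(C)$.

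Assume now that $(C)$ fails. The space of directions in which the derivative of $F$ vanishes identically is defined over $\Q$ and has codimension at most three. The codimension is exactly three, since $F$ is absolutely irreducible. A change of variables in $GL_{n+1}(\Z)$ alters heights by a bounded factor, so we may assume that $F=F(x_0,x_1,x_2)$.

The projection $\mathrm{pr}:U\to U'=\PP^2\setminus\{F=0\}$ is then a vector bundle. Over a field of characteristic zero, the Brauer group of affine space is that of the field. Applying this to the generic fibre, we see that $\alpha=\mathrm{pr}^*\alpha'$, where $\alpha'$ is the restriction of $\alpha$ to the zero section. The class $\alpha'$ is ramified along the plane cubic, for otherwise it would be constant and $\alpha$ would be unramified. It vanishes at the points $\mathrm{pr}(x_v)$. Hence $N(\alpha',X)\gg X^3/\sqrt{\log X}$ by the case $n=2$. Each zero of $\alpha'$ of height at most $X$ lifts to $\gg X^{n-2}$ zeros of $\alpha$ of height at most $X$, which completes the proof.
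\end{proof}

\section{Linear systems of conics}\label{sec:ex}

\begin{proof}[Proof of Corollary~\ref{intro:cor}]
Let $M_i$ be the symmetric matrix of $Q_i$. Put $M(x)=\sum x_iM_i$, $F=\det M$ and $Z=\{F=0\}$. The hypotheses force $n\geqslant2$. The smooth conics \eqref{intro:eq:conic} define a class $\alpha\in\Br(\PP^n\setminus Z)[2]$, which vanishes at $x$ exactly when the conic has a rational point.

Since the $Q_i$ have no common zero, the hypersurface \eqref{intro:eq:conic} in $\PP^n\times\PP^2$ is the projectivization of a vector bundle of rank $n$ over $\PP^2$. Its rational points are therefore Zariski dense, and $\alpha$ has a rational zero. It remains to check that $\alpha$ is ramified along $Z$.

Over the local ring of $Z$, the quadratic form can be diagonalized as $\langle a_1,a_2,a_3\rangle$, where $a_1,a_2$ are units and $a_3$ is a uniformizer. The residue of $\alpha$ is then $-a_1a_2$. For a large prime $p$, the conic above $x\in\PP^n(\F_p)$ has $p+1+p\chi(x)$ points. Here $\chi(x)=1$ for a pair of distinct rational lines, $\chi(x)=-1$ for a pair of conjugate lines, and $\chi(x)=0$ otherwise. Counting the points of the hypersurface through its two projections, we get
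\begin{equation*}
(p+1)\,\#\PP^n(\F_p)+p\sum_{x\in Z(\F_p)}\chi(x)=\#\PP^2(\F_p)\,\#\PP^{n-1}(\F_p),
\end{equation*}
whence $\sum\chi(x)\ll p^{n-2}$. On a dense open subset of $Z$, the number $\chi(x)$ is the Legendre symbol of $-a_1a_2$. If the residue were trivial, the sum would thus be $p^{n-1}+O(p^{n-3/2})$. So $\alpha$ is ramified, and Theorem~\ref{intro:thm} applies.

Finally, let $n=2$ and let $Z$ be a smooth cubic. Then $F$ is absolutely irreducible, and the $Q_i$ are independent because $Z$ is not a cone. Suppose that they have a common zero $y$. The linear map $x\mapsto M(x)y$ takes values in the plane orthogonal to $y$, so $M(x)y=0$ for some $x\neq0$. The adjugate of $M(x)$ is then a multiple of $yy^T$, and each $\partial F/\partial x_i$ at $x$ is a multiple of $Q_i(y)=0$. This contradicts the smoothness of $Z$.
\end{proof}

We close with some families covered by Corollary~\ref{intro:cor}. In each case $F$ is given up to a constant factor, and $N(X)$ is the number of smooth soluble conics of height at most $X$.

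\begin{itemize}
\item[-] Example 1: the net
\begin{equation*}
x_0(y_0^2+y_1y_2)+x_1(y_1^2+y_0y_2)+x_2(y_2^2+y_0y_1)=0.
\end{equation*}
Here $F=x_0^3+x_1^3+x_2^3-5x_0x_1x_2$ is smooth, and $N(X)\asymp X^3/\sqrt{\log X}$.

\item[-] Example 2: the web
\begin{equation*}
x_0(y_0^2+y_1^2+y_2^2)+2x_1y_0y_1+2x_2y_0y_2+2x_3y_1y_2=0.
\end{equation*}
Here $F=x_0^3-x_0(x_1^2+x_2^2+x_3^2)+2x_1x_2x_3$ defines Cayley's cubic surface with four nodes, and $N(X)\asymp X^4/\sqrt{\log X}$.

\item[-] Example 3: the Hankel conics $\sum_{0\leqslant i,j\leqslant2}x_{i+j}y_iy_j=0$. Here $F$ is the catalecticant of a binary quartic, and $N(X)\asymp X^5/\sqrt{\log X}$.

\item[-] Example 4: all plane conics. Here $N(X)\asymp X^6/\sqrt{\log X}$, which recovers the theorem of Hooley \cite{hoo2}.
\end{itemize}

\end{document}
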